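\documentclass{amsart}

\usepackage{amsmath,amssymb}
\usepackage{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{fact}[theorem]{Fact}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{problem}[theorem]{Problem}

\newcommand{\bbG}{\mathbb{G}}
\newcommand{\bbY}{\mathbb{Y}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\fW}{\mathfrak{W}}
\newcommand{\PA}{\mathbf{PA}}
\newcommand{\EA}{\mathbf{EA}}
\newcommand{\CH}{\mathbf{CH}}
\newcommand{\ZFC}{\mathbf{ZFC}}
\newcommand{\ZFDC}{\mathbf{ZF}+\mathbf{DC}}
\newcommand{\SSy}{\mathrm{SSy}}
\newcommand{\Fin}{\mathrm{Fin}}
\newcommand{\pr}{\operatorname{par}}
\newcommand{\st}{\operatorname{st}}
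\newcommand{\cl}{\operatorname{cl}}
\newcommand{\Th}{\operatorname{Th}}

\newenvironment{PROOF}[1]
{\begin{proof}\renewcommand{\qedsymbol}{$\square_{\text{#1}}$}}
{\end{proof}}

\begin{document}

\title{On Scott's problem and the continuum hypothesis}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every Scott set is the standard system of a model of Peano arithmetic if and only if $2^{\aleph_0}=\aleph_1$. When this equality fails, there are counterexamples of each size from $\aleph_2$ to $2^{\aleph_0}$, and they can be taken closed under the Turing jump and the hyperjump. The obstruction is a two-coloring of the graph $\mathbb{G}_1$ supplied by a nonstandard integer. It also shows that no Borel model of arithmetic codes all reals, and that in Solovay's model no model of arithmetic does.
\end{abstract}

\maketitle
\numberwithin{equation}{section}
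\setcounter{section}{-1}

\section{Introduction}

Each element of a nonstandard model $M$ of Peano arithmetic codes a subset of $\omega$ through its binary digits. The family $\SSy(M)$ of these subsets, the standard system of $M$, is a basic invariant of the model. It connects the model theory of arithmetic with computability theory and reverse mathematics.

It goes back to D. Scott \cite{Sc} that a standard system is a Turing ideal in which every infinite binary tree has a branch. Such families are now called Scott sets, and Scott showed that every countable one is a standard system. J. Knight and M. Nadel \cite{KN} extended this to size $\aleph_1$, so the two notions coincide under $\CH$. Whether they coincide in $\ZFC$ is known as Scott's problem, see \cite[Chapter 12]{KS}.

There are positive results beyond $\aleph_1$. V. Gitman \cite{Gi} proved from the proper forcing axiom that an arithmetically closed Scott set is a standard system, provided that its quotient by the finite sets is a proper forcing notion. A. Enayat \cite{En} constructed arithmetically closed families to which her ultrapower method does not apply, and A. Enayat and S. Shelah \cite{ES} found a Borel one with improper quotient. A. Dolich, J. Knight, K. Lange and D. Marker \cite{DKLM} solved the analogous problem positively for real closed fields and for Presburger arithmetic. We are not aware of an earlier counterexample to Scott's problem in any model of $\ZFC$.

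We show that a counterexample exists whenever $\CH$ fails (Theorem \ref{main} and Corollary \ref{cor}). Thus the bound of Knight and Nadel is sharp, and properness cannot be dropped from Gitman's theorem. The counterexample can be closed under any countably many Borel operations given in advance. It works for elementary arithmetic as well, and even for a decidable theory, the weak monadic theory of $(\omega,<)$. We also consider whether a model that codes \emph{all} reals can be Borel, or can be obtained without the axiom of choice. We have seen these questions attributed to H. Woodin and V. Kanovei, respectively. Theorem \ref{def} answers both negatively, the second relative to an inaccessible cardinal.

One step of our proof has a parallel in the work of M. Po\'or and S. Shelah \cite{PS} on weak Borel chromatic numbers (see also \cite{KST}, \cite{GG}). Let $\bbG_1$ be the graph joining reals that differ in exactly one digit. Their lower bound for the number of Borel $\bbG_1$-independent sets needed to cover $2^\omega$ is proved in a product forcing. A small family of such sets depends on few coordinates, and at a Silver coordinate outside this support the generic real is steered out of each of them by changing one digit. We observe that a model of arithmetic produces $\bbG_1$-independent sets, by counting digits modulo $2$ up to a nonstandard number. We then build a Scott set from a product, so that each of its members has finite support, and likewise change one digit at a fresh coordinate. We argue by Baire category, which is why no forcing extension is needed.

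Some other ingredients have precedents. That a nonstandard integer yields a set without the Baire property is classical. Spending each of infinitely many coordinates on a single change of parity is a device of D. Chodounsk\'y and O. Guzm\'an \cite{CG}. Free sets on $\aleph_2$ go back to K. Kuratowski \cite{Ku}, and the best known use of them against a representation problem is probably that of F. Wehrung \cite{We}.

\section{Preliminaries, notations}

Reals are elements of $2^\omega$, identified with subsets of $\omega$ when convenient. We add reals coordinatewise modulo $2$. The zero is $\bar 0$, and $\delta_i$ is the real whose only $1$ is at place $i$. The group generated by the $\delta_i$'s is denoted by $\Fin$, and it always carries the \emph{discrete} topology. For $d\in\Fin$ let $\pr(d)\in\{0,1\}$ be the parity of the number of $1$'s in $d$. Sums of bits are taken modulo $2$. For a finite binary sequence $s$ we write $[s]$ for the set of reals extending $s$.

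We partition $\omega$ into the arithmetic progressions
\[ C_e=\{2^e(2i+1)-1:\ i\in\omega\}\qquad(e\in\omega), \]
called columns. The $e$'th column of a real $x$ is the real $x^{[e]}$ given by $x^{[e]}(i)=x(2^e(2i+1)-1)$. The map $x\mapsto\langle x^{[e]}: e\in\omega\rangle$ is a homeomorphism from $2^\omega$ onto $(2^\omega)^\omega$.

A Turing ideal is a nonempty set of reals closed under joins and downward closed under Turing reducibility. It is a \emph{Scott set} if it contains a branch of each infinite binary tree coded in it. It is \emph{arithmetically closed} if it is closed under the Turing jump, and then it is a Scott set.

By $\EA$ we mean elementary arithmetic, $I\Delta_0+\exp$, which is a subtheory of $\PA$. In this theory $j\in a$ says that the $j$'th binary digit of $a$ is $1$, so every element is both a \emph{number} and a \emph{set}. For a nonstandard $M\models\EA$ put
\[ \st(a)=\{j\in\omega:\ M\models j\in a\},\qquad \SSy(M)=\{\st(a):\ a\in M\}. \]
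The theory $\EA$ can count the elements of a set. It proves induction and bounded comprehension for \emph{elementary} formulas, that is, bounded formulas in the language with exponentiation (see \cite[Chapter I]{HP}). In particular overspill holds: an elementary formula with parameters that is true of all standard numbers is true of some nonstandard one.

Let $\fW=(\omega,[\omega]^{<\omega},<,\in)$, a structure with a sort of numbers and a sort of sets. Its theory is decidable \cite{Bu}. Each natural number, each column $C_e$, and the property of having odd size are definable in $\fW$, by formulas that can be found effectively. So $\st(a)$ also makes sense for a set $a$ in a model of $\Th(\fW)$. For a Scott set $\cX$, a structure is \emph{$\cX$-saturated} if the type of each finite tuple is coded in $\cX$, and each finitely satisfiable partial type over a finite tuple that is coded in $\cX$ is realized. This is the notion studied in \cite{DKLM}.

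The \emph{C-sets} of a Polish space form the least $\sigma$-algebra that contains the open sets and is closed under the Suslin operation. They have the Baire property \cite[\S29]{Ke}. Preimages commute with the Suslin operation, so C-measurable functions are closed under composition. Borel functions and the hyperjump are C-measurable.

We quote the following results.

\begin{fact}[\cite{Sc}, \cite{KN}]\label{KN}
Every Scott set of size at most $\aleph_1$ is the standard system of a model of $\PA$.
\end{fact}

\begin{fact}[Kuratowski--Ulam, {\cite[8.41]{Ke}}]\label{KU}
Let $X,Y$ be Polish spaces and let $B\subseteq X\times Y$ have the Baire property. Then the section $B_x$ has the Baire property for comeager many $x$. Moreover, $B$ is meager if and only if $B_x$ is meager for comeager many $x$.
\end{fact}

\begin{fact}[Mycielski, {\cite[19.1]{Ke}}]\label{My}
Given meager sets $B_i\subseteq(2^\omega)^{m_i}$ $(i\in\omega)$, there is a nonempty perfect $K\subseteq2^\omega$ such that no tuple of pairwise distinct members of $K$ belongs to any $B_i$.
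\end{fact}

\section{The construction}

\begin{definition}
Let $u,v,x,x'$ be reals. The pair $(u,v)$ \emph{resolves} the pair $(x,x')$ if
\[ u(e)+v(e)=\pr\big(x^{[e]}+(x')^{[e]}\big) \]
for every $e$ such that $x^{[e]}+(x')^{[e]}\in\Fin$.
\end{definition}

A resolving pair can always be found arithmetically from $x$ and $x'$ together. The issue will be whether $u$ can be found without $x'$, and $v$ without $x$.

\begin{definition}
A family $\cF$ of functions $(2^\omega)^m\to2^\omega$ (for various $m\geq1$) is \emph{admissible} if
\begin{enumerate}[label=$(\roman*)$]
\item it is countable, and its members are C-measurable,
\item it contains the projections and is closed under composition,
\item it contains the join, the Turing jump, and for each Turing functional $\Phi$ the map sending $x$ to $\Phi^x$ if this is a real, and to $\bar0$ otherwise.
\end{enumerate}
For a nonempty $Q\subseteq2^\omega$ let $\cl_\cF(Q)$ be the set of all values of functions from $\cF$ on tuples from $Q$.
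\end{definition}

Any countably many C-measurable functions belong to a single admissible family. The set $\cl_\cF(Q)$ is an arithmetically closed Scott set of size $|Q|+\aleph_0$, and it is closed under $\cF$. Our main result is the following theorem of $\ZFC$.

\begin{theorem}\label{main}
For every admissible $\cF$ there is a nonempty perfect set $P\subseteq2^\omega$ such that for each nonempty $Q\subseteq P$, with $\cX=\cl_\cF(Q)$, the following are equivalent:
\begin{enumerate}[label=$(\alph*)$]
\item $|Q|\leq\aleph_1$,
\item $\cX$ is the standard system of a model of $\PA$,
\item $\cX$ is the standard system of a model of $\EA$.
\end{enumerate}
Moreover, if $|Q|\geq\aleph_2$, then $\Th(\fW)$ has no $\cX$-saturated model.
\end{theorem}

\begin{PROOF}{Theorem \ref{main}}
We begin with the product from which $P$ will be read off.

\begin{definition}\label{prod}\leavevmode
\begin{enumerate}[label=$(\mathrm{D}\arabic*)$]
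\item Let $\langle(s_e,t_e):e\in\omega\rangle$ list, without repetition, all ordered pairs of distinct binary sequences of the same finite length.
\item Let $\bbY=(2^\omega\times\Fin)^\omega$, a Polish space. We write its elements as $\bar y=\langle(y_e,d_e):e\in\omega\rangle$.
\item For $\bar y\in\bbY$ and $\eta\in2^\omega$ define the real $x(\bar y,\eta)$ by
\[
x(\bar y,\eta)^{[e]}=
\begin{cases}
y_e, & \text{if } \eta\in[s_e],\\
y_e+d_e, & \text{if } \eta\in[t_e],\\
\bar0, & \text{otherwise.}
\end{cases}
\]
This is a continuous function of $(\bar y,\eta)$.
\end{enumerate}
\end{definition}

Next we name what a model contributes.

\begin{definition}\label{mod}\leavevmode
\begin{enumerate}[label=$(\mathrm{D}\arabic*)$,start=4]
\item A structure $M$ \emph{represents} a Scott set $\cX$ if it is either a nonstandard model of $\EA$ with $\SSy(M)=\cX$, or an $\cX$-saturated model of $\Th(\fW)$. In both cases $\cX$ consists exactly of the reals $\st(a)$, where $a$ is a set of $M$.
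\item For a set $a$ and a nonstandard number $n$ of $M$ define $\sigma(a,n)\in2^\omega$ by
\[ \sigma(a,n)(e)=1\iff M\models\text{``$a\cap C_e\cap[0,n)$ has odd size''}. \]
\item For reals $x,x'$ let $R(x,x')$ be the set of those $j\in\omega$ for which $x(j')=x'(j')$ holds for all $j'\geq j$ in the column of $j$.
\item A number $n$ of $M$ \emph{links} the sets $a$ and $b$ if it is nonstandard, and for all $e\in\omega$ and $j\in C_e\cap R(\st(a),\st(b))$,
\[ M\models\text{``$a$ and $b$ agree on $C_e\cap[j,n)$''}. \]
Note that any smaller nonstandard number then links $a$ and $b$ too.
\end{enumerate}
\end{definition}

We will establish three statements.

\begin{enumerate}[label=$(\circledast)_{\arabic*}$,ref=$(\circledast)_{\arabic*}$]
\item\label{c1} There are $\bar y\in\bbY$ and a nonempty perfect $K\subseteq2^\omega$ with the following property. Put $x_\eta=x(\bar y,\eta)$, and $\cX(I)=\cl_\cF(\{x_\eta:\eta\in I\})$ for nonempty $I\subseteq K$. If $\eta\neq\nu$ are in $K$,
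\[ u\in\cX(K\setminus\{\nu\})\quad\text{and}\quad v\in\cX(K\setminus\{\eta\}), \]
then $(u,v)$ does not resolve $(x_\eta,x_\nu)$.

\item\label{c2} Suppose that $M$ represents an arithmetically closed Scott set $\cX$, and that $a,b$ are sets of $M$. Then
\begin{itemize}
\item $\sigma(a,n)\in\cX$ for every nonstandard $n$,
\item some number links $a$ and $b$,
\item if $n$ links $a$ and $b$, then $(\sigma(a,n),\sigma(b,n))$ resolves $(\st(a),\st(b))$.
\end{itemize}

\item\label{c3} Suppose that $|I|\geq\aleph_2$, that $L$ is a linear order, and that $\ell:[I]^2\to L$. Let a finite set $F_n(\eta)\subseteq I$ be given for each $n\in L$ and $\eta\in I$. Then there are $\eta\neq\nu$ in $I$ and $n\leq\ell(\{\eta,\nu\})$ such that
\[ \nu\notin F_n(\eta)\quad\text{and}\quad\eta\notin F_n(\nu). \]
\end{enumerate}

Let us see why these suffice. Take $\bar y$ and $K$ from \ref{c1}, and let $P=\{x_\eta:\eta\in K\}$. The pair $(\bar0,\bar0)$ resolves any pair of the form $(x,x)$, so by \ref{c1} the continuous map $\eta\mapsto x_\eta$ is injective on $K$. Hence $P$ is perfect.

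The implication $(a)\Rightarrow(b)$ is Fact \ref{KN}, and $(b)\Rightarrow(c)$ is trivial. Both remaining assertions follow once we show that no structure represents $\cX(I)$ when $I\subseteq K$ and $|I|\geq\aleph_2$.

Suppose that $M$ does, and let $L$ be the linear order of its nonstandard numbers. For each $\eta\in I$ choose a set $a_\eta$ of $M$ with $\st(a_\eta)=x_\eta$. By \ref{c2} we can choose, for $\eta\neq\nu$ in $I$, a number $\ell(\{\eta,\nu\})\in L$ linking $a_\eta$ and $a_\nu$. Also by \ref{c2}, each $\sigma(a_\eta,n)$ belongs to $\cX(I)$. So there is a finite nonempty $F_n(\eta)\subseteq I$ with
\[ \sigma(a_\eta,n)\in\cX(F_n(\eta)). \]
Let $\eta,\nu,n$ be given by \ref{c3}. Then
\[ u=\sigma(a_\eta,n)\in\cX(K\setminus\{\nu\}),\qquad v=\sigma(a_\nu,n)\in\cX(K\setminus\{\eta\}). \]
Since $n$ links $a_\eta$ and $a_\nu$, the pair $(u,v)$ resolves $(x_\eta,x_\nu)$. This contradicts \ref{c1}.

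It remains to prove \ref{c1}--\ref{c3}. The first claim is the change of one digit at a fresh coordinate, with the space $Z$ standing for all the other coordinates. It expresses that $\bbG_1$ has no Baire measurable two-coloring.

\begin{claim}\label{flip}
Let $Z$ be a nonempty Polish space, and let $\varphi,\psi:Z\times2^\omega\to\{0,1\}$ be Baire measurable. Then the set of those $(z,y,d)\in Z\times2^\omega\times\Fin$ for which
\begin{equation}\label{eq}
\varphi(z,y)+\psi(z,y+d)=\pr(d)
\end{equation}
is not comeager.
\end{claim}

\begin{PROOF}{Claim \ref{flip}}
There is a nonempty open set $O\times[s]$ such that $\psi$ is constant on a comeager subset of it. Let $i$ be the length of $s$. The map $(z,y)\mapsto(z,y+\delta_i)$ is a homeomorphism of $O\times[s]$ onto itself. Therefore $\psi(z,y)=\psi(z,y+\delta_i)$ for comeager many $(z,y)\in O\times[s]$.

Suppose that \eqref{eq} holds on a comeager set. As $\Fin$ is discrete, for comeager many $(z,y)$ it holds both with $d=\bar0$ and with $d=\delta_i$. Adding the two equations gives $\psi(z,y)\neq\psi(z,y+\delta_i)$, a contradiction.
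\end{PROOF}

\begin{claim}\label{meager}
Let $m\geq2$, and let $f,f'\in\cF$ have $m-1$ arguments. Let $B(f,f')$ be the set of those $(\bar y,\eta_0,\dots,\eta_{m-1})\in\bbY\times(2^\omega)^m$ for which, writing $x_i=x(\bar y,\eta_i)$, the pair
\[ \big(f(x_0,x_2,\dots,x_{m-1}),\ f'(x_1,x_2,\dots,x_{m-1})\big) \]
resolves $(x_0,x_1)$. Then $B(f,f')$ is meager.
\end{claim}

\begin{PROOF}{Claim \ref{meager}}
The set $B(f,f')$ is a C-set, so it has the Baire property. If it is not meager, then it is comeager in a nonempty open set
\[ W=U\times[r_0]\times\dots\times[r_{m-1}], \]
where $U\subseteq\bbY$ is a basic open set that restricts only the coordinates below some $e_*$. By extending the $r_i$'s we may assume that they are pairwise distinct and of the same length, and that they are longer than $s_e$ for all $e<e_*$.

Let $e$ be the index with $(s_e,t_e)=(r_0,r_1)$. Then $e\geq e_*$, so we can write
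\[ W=Z\times2^\omega\times\Fin, \]
where the last two factors carry $(y,d)=(y_e,d_e)$ and $Z$ is the product of all other factors. By Definition \ref{prod}, on $W$ we have that
\begin{itemize}
\item $x_0$ is a continuous function of $(z,y)$, and $x_0^{[e]}=y$,
\item $x_1$ is a continuous function of $(z,y+d)$, and $x_1^{[e]}=y+d$,
\item for $i\geq2$ the real $x_i$ is a continuous function of $z$ alone, because $\eta_i$ extends neither $s_e$ nor $t_e$.
\end{itemize}
Hence there are C-measurable $\varphi,\psi:Z\times2^\omega\to\{0,1\}$ such that on $W$
\begin{align*}
f(x_0,x_2,\dots,x_{m-1})(e)&=\varphi(z,y),\\
f'(x_1,x_2,\dots,x_{m-1})(e)&=\psi(z,y+d).
\end{align*}
Since $x_0^{[e]}+x_1^{[e]}=d$, every point of $W\cap B(f,f')$ satisfies \eqref{eq}. This contradicts Claim \ref{flip}.
\end{PROOF}

\begin{claim}\label{p1}
Clause \ref{c1} holds.
\end{claim}

\begin{PROOF}{Claim \ref{p1}}
There are only countably many sets $B(f,f')$. By Claim \ref{meager} and Fact \ref{KU} we can fix $\bar y\in\bbY$ for which all the sections $B(f,f')_{\bar y}$ are meager. Let $K$ be given by Fact \ref{My} for these sections.

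Let $\eta,\nu,u,v$ be as in \ref{c1}. Fix expressions for $u$ and $v$ as values of functions from $\cF$, the first not using $x_\nu$ and the second not using $x_\eta$. Put $\eta_0=\eta$ and $\eta_1=\nu$, and let $\eta_2,\dots,\eta_{m-1}$ list without repetition the other members of $K$ occurring in these expressions. Composing with projections, we get $f,f'\in\cF$ such that
\[ u=f(x_{\eta_0},x_{\eta_2},\dots,x_{\eta_{m-1}}),\qquad v=f'(x_{\eta_1},x_{\eta_2},\dots,x_{\eta_{m-1}}). \]
The $\eta_i$'s are pairwise distinct members of $K$, so $(\bar y,\eta_0,\dots,\eta_{m-1})\notin B(f,f')$. That is, $(u,v)$ does not resolve $(x_\eta,x_\nu)$.
\end{PROOF}

\begin{claim}\label{p2}
Clause \ref{c2} holds.
\end{claim}

\begin{PROOF}{Claim \ref{p2}}
Let $x=\st(a)$, $x'=\st(b)$ and $R=R(x,x')$. The set $R$ is arithmetical in $x$ and $x'$, so $R\in\cX$.

First suppose that $M\models\EA$. The formula defining $\sigma(a,n)$ is elementary in $e,a,n$. By bounded comprehension some element of $M$ codes the set of all $e<n$ satisfying it, so $\sigma(a,n)\in\SSy(M)=\cX$. Now choose $c\in M$ with $\st(c)=R$, and consider the following elementary statement about $n$:
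\begin{quote}
whenever $j\leq j'<n$ are in the same column and $j\in c$, we have $j'\in a\leftrightarrow j'\in b$.
\end{quote}
By the definition of $R$ it holds for every standard $n$. By overspill it holds for some nonstandard $n$, and this $n$ links $a$ and $b$.

Next suppose that $M$ is an $\cX$-saturated model of $\Th(\fW)$. Then $\sigma(a,n)$ is computable from the type of $(a,n)$, so it is in $\cX$. Consider the partial type in the variable $n$ consisting of the formulas $n>k$ for $k\in\omega$, and the formulas
\[ \text{``$a$ and $b$ agree on $C_e\cap[j,n)$''}\qquad(e\in\omega,\ j\in C_e\cap R). \]
It is computable from $R$, and each finite part of it is satisfied by any large enough standard number. So it is realized, and a realization links $a$ and $b$.

Finally, in either case, let $n$ link $a$ and $b$, and let $x^{[e]}+(x')^{[e]}\in\Fin$. Choose a standard $j\in C_e$ above all the places in $C_e$ at which $x$ and $x'$ differ. Then $j\in R$, so in $M$ the sets $a$ and $b$ have the same intersection with $C_e\cap[j,n)$. This common part contributes equally to $\sigma(a,n)(e)$ and to $\sigma(b,n)(e)$. Therefore, modulo $2$,
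\begin{align*}
\sigma(a,n)(e)+\sigma(b,n)(e)&=|x\cap C_e\cap[0,j)|+|x'\cap C_e\cap[0,j)|\\
&=\pr\big(x^{[e]}+(x')^{[e]}\big).\qedhere
\end{align*}
\end{PROOF}

The last claim is the only place where the size of $I$ matters.

\begin{claim}\label{p3}
Clause \ref{c3} holds.
\end{claim}

\begin{PROOF}{Claim \ref{p3}}
We use the following standard fact.
\begin{enumerate}[label=$(\dagger)$,ref=$(\dagger)$]
\item\label{free} If $|I'|\geq\aleph_2$ and $H(\eta)\subseteq I'$ is countable for each $\eta\in I'$, then there are $\eta\neq\nu$ in $I'$ with $\nu\notin H(\eta)$ and $\eta\notin H(\nu)$.
\end{enumerate}
Indeed, take $J\subseteq I'$ of size $\aleph_1$, then $\nu\in I'$ outside $J\cup\bigcup_{\eta\in J}H(\eta)$, and then $\eta\in J\setminus H(\nu)$.

\emph{Case $i$: $L$ has a countable coinitial subset $L_0$.} Apply \ref{free} to the sets $H(\eta)=\bigcup_{n\in L_0}F_n(\eta)$, obtaining $\eta$ and $\nu$. Any $n\in L_0$ with $n\leq\ell(\{\eta,\nu\})$ is as required.

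\emph{Case $ii$: otherwise.} Then every countable subset of $L$ has a lower bound. Fix a countably infinite $J\subseteq I$. For each $\nu\in I\setminus J$ choose $n_\nu\in L$ such that
\[ n_\nu\leq\ell(\{\eta,\nu\})\quad\text{for all }\eta\in J, \]
and let $H(\nu)=\{\nu'\in I\setminus J:\ n_\nu\leq n_{\nu'}\}$. As $L$ is linear, any two $\nu,\nu'\in I\setminus J$ satisfy $\nu'\in H(\nu)$ or $\nu\in H(\nu')$. So by \ref{free} some $H(\nu_*)$ is uncountable.

Put $n=n_{\nu_*}$. Choose $\nu\in H(\nu_*)$ outside the countable set $\bigcup_{\eta\in J}F_n(\eta)$. Then choose $\eta\in J$ outside the finite set $F_n(\nu)$. We have $n\leq n_\nu\leq\ell(\{\eta,\nu\})$, so $\eta,\nu,n$ are as required.
\end{PROOF}

This completes the proof of the theorem.
\end{PROOF}

\begin{corollary}\label{cor}
Every Scott set is the standard system of a model of $\PA$ if and only if $\CH$ holds. For each cardinal $\kappa$ with $\aleph_2\leq\kappa\leq2^{\aleph_0}$ there is a Scott set of size $\kappa$, closed under the Turing jump and the hyperjump, which is not the standard system of any model of $\EA$.
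\end{corollary}

\begin{PROOF}{Corollary \ref{cor}}
Under $\CH$ use Fact \ref{KN}. For the rest apply Theorem \ref{main} to an admissible family containing the hyperjump and to a set $Q\subseteq P$ of size $\kappa$.
\end{PROOF}

The family $\cF$ cannot in general be allowed to have size $\aleph_1$. In the iterated Sacks model $2^{\aleph_0}=\aleph_2$, and there is a P-point with a base of size $\aleph_1$ \cite{BL}. There the next observation applies as soon as $\cF$ contains the constant functions with values in that base. Its proof is the usual ultrapower argument, as in \cite{Gi}.

\begin{observation}\label{pp}
If $\cB$ is a base of a P-point $\cU$, then every arithmetically closed Scott set $\cX\supseteq\cB$ is the standard system of a model of $\PA$.
\end{observation}

\begin{PROOF}{Observation \ref{pp}}
Let $M$ be the ultrapower of the standard model modulo $\cU$, formed with the functions $h:\omega\to\omega$ coded in $\cX$. As $\cX$ is arithmetically closed, {\L}o\'s's theorem holds and $M\models\PA$. Each $x\in\cX$ equals $\st([h])$ for $h(k)=\sum_{j<k}x(j)2^j$.

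Conversely, given $h$, let $A_j$ be the set of all $k$ such that the $j$'th binary digit of $h(k)$ is $1$. Choose $B\in\cB$ which, for every $j$, is almost contained in whichever of $A_j$ and $\omega\setminus A_j$ lies in $\cU$. Then $\st([h])=\{j: B\subseteq^*A_j\}$ is arithmetical in $h$ and $B$, so it belongs to $\cX$.
\end{PROOF}

\section{Models that code all reals}

The ultrapower of the standard model by a nonprincipal ultrafilter on $\omega$ has standard system $2^\omega$. We now show that no definable construction can replace it, whatever the size of the continuum.

\begin{definition}
A \emph{Borel model} of $\EA$ is a model whose universe is a Borel subset of a Polish space and whose operations are Borel. Equality may be interpreted by a Borel congruence.
\end{definition}

By \emph{Solovay's model} we mean the $L(\mathbb R)$ of the extension by the Levy collapse of an inaccessible cardinal to $\omega_1$.

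\begin{fact}\label{facts}\leavevmode
\begin{enumerate}[label=$(\arabic*)$,ref=$(\arabic*)$]
\item\label{GD} {\rm(\cite{GD})} In $\EA$ every $\Sigma_1$ formula is equivalent to an existential formula.
\item\label{JvN} {\rm(Jankov--von Neumann, \cite[18.1, 8.38]{Ke})} Let $X,Y$ be Polish, and let $S\subseteq X\times Y$ be a Borel set with comeager many nonempty sections $S_x$. Then $S$ contains the graph of a continuous function defined on a dense $G_\delta$ subset of $X$.
\item\label{So} {\rm(\cite{So})} Solovay's model satisfies $\ZFDC$, and in it every subset of a Polish space has the Baire property. Moreover, in it, if $X$ is a perfect Polish space and $S\subseteq X\times2^\omega$ has comeager many nonempty sections, then $S$ contains the graph of a function with comeager domain.
\end{enumerate}
\end{fact}

\begin{theorem}\label{def}
No Borel model of $\EA$ has standard system $2^\omega$. In Solovay's model no model of $\EA$ has standard system $2^\omega$.
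\end{theorem}

\begin{PROOF}{Theorem \ref{def}}
Suppose that $M\models\EA$ and $\SSy(M)=2^\omega$. We keep the notation of Definitions \ref{prod} and \ref{mod}. Note that Fact \ref{KU} and Claims \ref{flip} and \ref{p2} are provable in $\ZFDC$.

For $\bar y\in\bbY$ let $x^0(\bar y)$ be the real with columns $y_e$, and let $x^1(\bar y)$ be the real with columns $y_e+d_e$. Both maps $\bbY\to2^\omega$ are continuous and open, so preimages of comeager sets are comeager. In each of the two situations we will find comeager sets $D\subseteq2^\omega$ and $D'\subseteq\bbY$, and functions $a:D\to M$ and $\ell:D'\to M$, such that
\begin{enumerate}[label=$(\boxtimes)_{\arabic*}$,ref=$(\boxtimes)_{\arabic*}$]
\item\label{b1} $\st(a(x))=x$ for $x\in D$,
\item\label{b2} if $\bar y\in D'$, then $x^0(\bar y),x^1(\bar y)\in D$, and $\ell(\bar y)$ links $a(x^0(\bar y))$ and $a(x^1(\bar y))$,
\item\label{b3} the set $T=\{(\bar y',\bar y)\in D'\times D':\ \ell(\bar y')\leq\ell(\bar y)\}$ has the Baire property, and so does $\{x\in D:\ \sigma(a(x),n)(e)=1\}$ for each nonstandard $n$ and each $e\in\omega$.
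\end{enumerate}

\begin{claim}\label{no}
Clauses \ref{b1}--\ref{b3} are contradictory.
\end{claim}

\begin{PROOF}{Claim \ref{no}}
The set $T$ and its mirror image cover $D'\times D'$, so $T$ is not meager. By Fact \ref{KU} there is $\bar y'\in D'$ such that, with $n=\ell(\bar y')$, the set
\[ \{\bar y\in D':\ n\leq\ell(\bar y)\} \]
is comeager in some nonempty basic open $U\subseteq\bbY$. Choose a coordinate $e$ that $U$ does not restrict. Write $U=Z\times2^\omega\times\Fin$, where the last two factors carry $(y,d)=(y_e,d_e)$. On $U$ we have
\[ x^0(\bar y)=g_0(z,y),\qquad x^1(\bar y)=g_1(z,y+d) \]
for continuous open maps $g_0,g_1:Z\times2^\omega\to2^\omega$.

Let $\tau(x)=\sigma(a(x),n)(e)$ for $x\in D$, and $\tau(x)=0$ otherwise. By \ref{b3} the functions $\varphi=\tau\circ g_0$ and $\psi=\tau\circ g_1$ are Baire measurable. For comeager many $\bar y\in U$ the number $n$ links $a(x^0(\bar y))$ and $a(x^1(\bar y))$. By Claim \ref{p2} each such $\bar y$ satisfies \eqref{eq}, which contradicts Claim \ref{flip}.
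\end{PROOF}

Suppose first that $M$ is Borel. Existential formulas define analytic sets in $M$. An elementary formula and its negation are both equivalent in $\EA$ to $\Sigma_1$ formulas. So by Fact \ref{facts}\ref{GD} and Suslin's theorem every elementary formula defines a Borel set. It follows that the relations ``$\st(a)=x$'', ``$\sigma(a,n)(e)=1$'' and ``$n$ links $a$ and $b$'' are Borel, as is the order of $M$.

By Fact \ref{facts}\ref{JvN} there is a continuous function $a$ on a dense $G_\delta$ set $D$ that satisfies \ref{b1}. The set of pairs $(\bar y,n)$ such that $x^0(\bar y),x^1(\bar y)\in D$ and $n$ links their images under $a$ is Borel. By Claim \ref{p2} comeager many of its sections are nonempty. A second application of Fact \ref{facts}\ref{JvN} gives a continuous $\ell$ on a dense $G_\delta$ set $D'$ that satisfies \ref{b2}. The sets in \ref{b3} are then Borel.

Now work in Solovay's model, where \ref{b3} is automatic. As in any $L(\mathbb R)$, there is a surjection $\pi:\lambda\times2^\omega\to M$ for some ordinal $\lambda$. Let $X$ be a perfect Polish space, and let $S\subseteq X\times M$ have comeager many nonempty sections. For each $x$ with $S_x\neq\emptyset$ let $\xi(x)$ be the least $\xi$ such that $\pi(\xi,r)\in S_x$ for some real $r$. Apply Fact \ref{facts}\ref{So} to the set of pairs $(x,r)$ with $\pi(\xi(x),r)\in S_x$. We obtain that $S$ contains the graph of a function with comeager domain. Using this twice, as in the Borel case, gives $a$ and $\ell$.

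In both situations Claim \ref{no} finishes the proof.
\end{PROOF}

\begin{problem}
Is it consistent that some arithmetically closed Scott set whose quotient by the finite sets is proper fails to be a standard system?
\end{problem}

\begin{problem}
Assume that $\CH$ fails. Let $\lambda$ be the least size of a set $\cB$ of reals such that every arithmetically closed Scott set containing $\cB$ is a standard system. By Theorem \ref{main} this cardinal is uncountable, and by Observation \ref{pp} it can be smaller than $2^{\aleph_0}$. How does it compare with the weak Borel chromatic number of $\bbG_1$?
\end{problem}

\begin{problem}
Which complete decidable theories have an $\cX$-saturated model for every Scott set $\cX$, provably in $\ZFC$? Presburger arithmetic does by \cite{DKLM}, while $\Th(\fW)$ does not.
\end{problem}

\end{document}
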